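\documentclass{article}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\textbf{#1.} }{\ \rule{0.5em}{0.5em}}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title{Stochastic integral representation of the Wasserstein cost of the Brownian occupation measure and limit theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the limit law of the centered squared Wasserstein distance between the empirical measure of a Brownian motion on the flat torus and the uniform measure, in every dimension $d\geq4$. It is a series of centered chi-square variables for $d\leq7$, and it is Gaussian for $d\geq8$. The proof combines the Clark-Ocone formula with a deterministic estimate on the response of the optimal transport potential to a local change of the measure.
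\end{abstract}

\section{Introduction}

Let $X=\{X_t,t\geq0\}$ be a standard Brownian motion on the torus $\R^d/\mathbb{Z}^d$, and let $m$ be the uniform measure. We consider the random variable
\[
\Lambda_t=\mathbb{W}_2^2\Big(\frac1t\int_0^t\delta_{X_s}ds,\ m\Big),
\]
where $\mathbb{W}_2$ is the quadratic Wasserstein distance. Its law does not depend on the starting point. Denote by $\lambda_1\leq\lambda_2\leq\cdots$ the numbers $4\pi^2|k|^2$, $k\in\mathbb{Z}^d\setminus\{0\}$, repeated according to multiplicity, and let $\eta_1,\eta_2,\ldots$ be independent $N(0,1)$ random variables.

Wang and Zhu \cite{WZ} proved, on general compact manifolds, a theorem which says here that $t\Lambda_t$ converges in law to $\sum_j4\eta_j^2/\lambda_j^2$ when $d\leq3$. For $d\geq4$ this series diverges, and $\E\Lambda_t$ has order $t^{-1}\log t$ if $d=4$ and $t^{-2/(d-2)}$ if $d\geq5$. The asymptotics of the mean in these dimensions are studied in \cite{WZ,TWZ,MT,HGT}. As far as we know, neither a limit law nor the order of the variance was known in any dimension $d\geq4$. We prove the following result.

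\begin{theorem}\label{thm1}
Let $t$ tend to infinity.

(i) If $4\leq d\leq7$, then
\[
t(\Lambda_t-\E\Lambda_t)\overset{\mathcal{L}}{\longrightarrow}\sum_{j=1}^\infty\frac{4(\eta_j^2-1)}{\lambda_j^2},
\qquad t^2\Var\Lambda_t\longrightarrow32\sum_{j=1}^\infty\lambda_j^{-4}.
\]

(ii) If $d\geq8$, then
\[
\frac{\Lambda_t-\E\Lambda_t}{\sqrt{\Var\Lambda_t}}\overset{\mathcal{L}}{\longrightarrow}N(0,1),
\qquad\Var\Lambda_t=t^{-\frac{d+4}{d-2}+o(1)}.
\]
For $d=8$ we also have $\Var\Lambda_t\geq c\,t^{-2}\log t$, with $c>0$.
\end{theorem}

Thus the law of Wang and Zhu persists, after centering, up to dimension seven, although for $d\geq5$ the mean is produced at the microscopic scale $t^{-1/(d-2)}$. In case (ii) we do not identify the factor $t^{o(1)}$.

The fluctuations of the cost for independent uniform points on the torus are the subject of the recent papers of Feng and Mordant \cite{FM} and Feng \cite{Fe}. For independent points the linearized cost changes behavior in dimension four. In our problem the mass lies on one curve. Resampling the curve over one mixing time moves a large amount of mass, and the resulting change of cost is small only because of a cancellation along the curve.

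To capture this cancellation we follow the method introduced by Hu and Nualart \cite{HN} for the $L^2$ modulus of Brownian local time. The cost is written as a stochastic integral by the Clark-Ocone formula, the integrand is expanded as a backward martingale, and the limit law is deduced from the behavior of the quadratic variation. In \cite{HN} the integrand is explicit. Here it is not, and we control it through second differences of the cost, in the spirit of Chatterjee's second order Poincar\'e inequalities \cite{Ch}. The main new estimate is Proposition \ref{sens}. It says that the transport potential responds to a local change of the measure like the Newtonian potential, up to a pointwise error of the size of a dipole field. The comparison with the Poisson equation goes back to \cite{CLPS,AST}.

Section 2 contains the notation and the stochastic integral representation. The deterministic estimates are established in Section 3, and Theorem \ref{thm1} is proved in Section 4.

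\section{Stochastic integral representation of the cost}

From now on $d\geq4$. We denote by $C$ and $c$ positive constants that do not depend on $t$. Set
\[
L=t^{1/(d-2)},\qquad T=L^d,\qquad\T=\R^d/L\mathbb{Z}^d,\qquad B_s=LX_{s/L^2},
\]
with $B_0=0$. Functions and measures on $\T$ are identified with periodic ones on $\R^d$. For $x\in\T$, $|x|$ is the distance to $0$, and $B(x,r)$ is always a closed ball of $\R^d$. The occupation measure $\int\delta_{\omega_s}ds$ of a path $\omega$ is denoted by $\mu^\omega$. For a measure $\mu$ of mass $T$ on $\T$, let $\cE(\mu)$ be the optimal quadratic cost of transporting the Lebesgue measure onto $\mu$. If $B$ is run on $[0,T]$, then
\begin{equation}\label{scale}
\Lambda_t=L^{-d-2}\cE(\mu^B),\qquad t\Lambda_t=L^{-4}\cE(\mu^B).
\end{equation}

Let $p_s$ and $P_s$ be the heat kernel and the semigroup of $B$. The Green function $G=\frac12\int_0^\infty(p_s-L^{-d})ds$ satisfies $-\Delta G=\delta_0-L^{-d}$. Fix a smooth radial probability density $\theta$ supported in the unit ball, and set $\theta_s=s^{-d}\theta(\cdot/s)$, $\Gamma=G*\theta$ and $\varphi_\mu=\Gamma*\mu$. The Gaussian bounds on $p_s$ give the standard estimates
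\begin{gather}
|\nabla^jG(x)|\leq C|x|^{2-d-j},\qquad|\nabla^j(G*\theta_s)(x)|\leq C(s+|x|)^{2-d-j}\quad(j\geq0),\label{green}\\
|\nabla^j(G*\Gamma)(x)|\leq C(1+|x|)^{4-d-j}\quad(j\geq1),\label{green2}\\
G*G(x)=c_d|x|^{4-d}+O(L^{4-d})\quad(d\geq5),\label{green3}
\end{gather}
with $c_d>0$. We write $k_b(x)=(1+|x|)^{b-d}$ for $1\leq b\leq d$, and $k_b=L^{b-d}$ for $b>d$. Then
\begin{equation}\label{conv}
\int_\T|y-x|^{1-d}k_b(y)dy\leq Ck_{b+1}(x)\log L.
\end{equation}

We recall some facts on optimal transport (see \cite{Co}). There is a unique periodic function $u=u_\mu$ of mean zero such that $\psi(y)=\frac12|y|^2+u(y)$ is convex and $\nabla\psi$ maps the Lebesgue measure of $\R^d$ onto $\mu$. It is $CL$-Lipschitz and depends continuously on $\mu$ in the uniform norm. The Legendre transform of $\psi$ is $\psi^*(x)=\frac12|x|^2-v(x)$, where
\begin{equation}\label{v}
v(x)=v_\mu(x)=\min_{y\in\R^d}\Big\{u(y)+\frac12|x-y|^2\Big\},
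\end{equation}
and the minimum is attained at $y$ if $x\in\partial\psi(y)$. If $\|\nabla u\|_\infty\leq K$, then $\partial\psi(y)\subset B(y,K)$, the function $v$ is $K$-Lipschitz, and $0\leq u-v\leq K^2/2$.

We call $w_\mu$ a first variation of a functional $F$ if
\begin{equation}\label{var}
F(\mu')-F(\mu)=\int_0^1\int_\T w_{(1-s)\mu+s\mu'}\,d(\mu'-\mu)\,ds
\end{equation}
for all measures $\mu,\mu'$ of mass $T$. By Kantorovich duality $\cE$ is convex and $2v_\mu$ is a subgradient, hence a first variation. For $1\leq R\leq L/4$ we make the decomposition
\[
\cE=Q_R+F_R,\qquad Q_R(\mu)=\iint G*\theta_R(x-y)\,\mu(dx)\mu(dy).
\]
A first variation of $Q_R$ is $2G*\theta_R*\mu$. These functionals are invariant under translations and under $x\mapsto-x$. Their expectations and variances always refer to their values at $\mu^B$.

For $r\leq T$, the path seen backward from time $r$,
\[
W^r_s=B_{r-s}-B_r,\qquad0\leq s\leq r,
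\]
is a Brownian motion started at $0$.

\begin{proposition}\label{rep}
Let $F$ be one of $\cE$, $Q_R$, $F_R$. Then
\begin{equation}\label{co}
F(\mu^B)=\E F+\int_0^TH_r\cdot dB_r,\qquad H_r=\bH_r(W^r),
\end{equation}
where $|H_r|\leq L^C$ and $\E H_r=0$. For each coordinate vector $\mathbf{e}$ and almost every Brownian path $\omega$ on $[0,r]$,
\begin{equation}\label{H}
\bH_r(\omega)\cdot\mathbf{e}=\lim_{h\downarrow0}\frac1h\E\big[F(\mu^\omega+\mu^{Y'})-F(\mu^\omega+\mu^Y)\big],
\end{equation}
where $Y$ and $Y'$ are Brownian motions on $[0,T-r]$ started at $0$ and $h\mathbf{e}$. For $F=Q_1$ we have
\begin{equation}\label{HQ}
\bH_r(\omega)=-2\int_0^r\nabla\Gamma_r(\omega_s)ds,\qquad\Gamma_r=\int_0^{T-r}P_s\Gamma\,ds.
\end{equation}
\end{proposition}

\begin{proof}
By (\ref{var}), the map $\omega\mapsto F(\mu^\omega)$ is $L^C$-Lipschitz on $L^1([0,T];\R^d)$. A Lipschitz function on a separable Banach space is G\^ateaux differentiable almost everywhere for any nondegenerate Gaussian measure, and it belongs to $\mathbb{D}^{1,2}$ (see \cite[Section 5.11]{Bo}). Hence the Malliavin derivative $D_rF\cdot\mathbf{e}$ is the derivative in the direction $\mathbf{e}I_{[r,T]}$.

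The Clark-Ocone formula \cite{Nu} gives (\ref{co}) with $H_r=\E[D_rF|\mathcal{F}_r]$, where $\mathcal{F}_r$ is the filtration of $B$. Dominated convergence and a translation by $-B_r$ yield (\ref{H}). The expectation of $F$ along the path $B+h\mathbf{e}I_{[r,T]}$ is even in $h$, so $\E H_r=0$. Finally, $D_rQ_1=2\int_0^r\int_r^T\nabla\Gamma(B_s-B_{s'})\,ds\,ds'$, which implies (\ref{HQ}).
\end{proof}

\section{Estimates for the transport potential}

In this section all the measures are deterministic. Let $\mu_1,\mu_2$ have mass $T$ and potentials $u_1,u_2$ with $\|\nabla u_i\|_\infty\leq K$. For a smooth periodic function $f$, Taylor's formula applied to $f(y+\nabla u_1)-f(y+\nabla u_2)$ gives
\begin{multline}\label{taylor}
\Big|\int_\T f\,d(\mu_1-\mu_2)-\int_\T\nabla f\cdot\nabla(u_1-u_2)\Big|\\
\leq\int_\T(|\nabla u_1|+|\nabla u_2|)\,|\nabla(u_1-u_2)|\sup_{B(y,K)}|\nabla^2f|\,dy.
\end{multline}

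Our first estimate is a global form of the large-scale regularity theory of Goldman, Huesmann and Otto \cite{GHO} (see also \cite{GH,GKT}). We give a direct proof of the form that we need.

\begin{proposition}\label{sup}
For any measure $\mu$ of mass $T$, $\|\nabla u_\mu\|_\infty\leq C(1+\|\nabla\varphi_\mu\|_\infty)$.
\end{proposition}

\begin{proof}
Set $n=1+\|\nabla\varphi\|_\infty$ and $a(r)^2=\sup_xr^{-d}\int_{B(x,r)}|\nabla u|^2$. Then $a(r)\leq2^{d/2}a(2r)$, and $a(r')\leq Ca(r)$ for $r'\geq r$. Let $\kappa<1/2$ and $\varepsilon$ be small constants, to be chosen in this order. Suppose that
\begin{equation}\label{small}
s:=\kappa r\geq1,\qquad a(r)\leq\varepsilon r.
\end{equation}

We first claim that $\|\nabla u\|_\infty\leq s$. If $|\nabla u(y)|>s$, the monotonicity of $\nabla\psi$ gives $|\nabla u(y')|\geq s/2-|y'-y|$ whenever $y'-y$ makes an angle at most $\pi/3$ with $\nabla u(y)$. Then $a(r)^2\geq c\kappa^{d+2}r^2$, which is impossible for small $\varepsilon$.

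Apply (\ref{taylor}) to $\mu$ and the Lebesgue measure, with $f=\partial_i(\Gamma*\theta_s)(x-\cdot)$. By (\ref{green}),
\[
|\nabla(u*\theta*\theta_s-\varphi*\theta_s)(x)|\leq C\int_\T\frac{|\nabla u(y)|^2dy}{(s+|x-y|)^{d+1}}\leq C\kappa^{-d-1}\varepsilon\,a(r).
\]
The quadratic mean of $u-u*\theta*\theta_s$ on $B(x,4r)$ is at most $Csa(r)$. Hence the function $w=u-u*\theta*\theta_s(x)$ satisfies
\[
r^{-d}\int_{B(x,4r)}w^2\leq Cr^2(n+\delta a(r))^2,\qquad\delta=\kappa+\kappa^{-d-1}\varepsilon.
\]

Let $0\leq\zeta\leq1$ be equal to $1$ on $B(x,2r)$ and supported in $B(x,3r)$, with $|\nabla\zeta|\leq C/r$. Put $\bar y=y+\nabla u(y)+z$ for $|z|\leq1$, so that $|\bar y-y|\leq r$. Since $-\Delta\varphi=\mu*\theta-1$,
\[
\int\nabla(\zeta w)\cdot\nabla\varphi=\iint\big\{\zeta(\bar y)[w(\bar y)-w(y)]+w(y)[\zeta(\bar y)-\zeta(y)]\big\}\theta(z)\,dz\,dy.
\]
The convexity of $\psi$ implies $w(\bar y)-w(y)\geq\frac12(|\nabla u(y)|^2-|z|^2)$. Therefore
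\[
\int_{B(x,r)}|\nabla u|^2\leq Cr^d+Cn\int_{B(x,4r)}\Big(|\nabla u|+\frac{|w|}r\Big)+\frac Cr\int_{B(x,4r)}|w|(1+|\nabla u|).
\]
Taking the supremum in $x$ we obtain $a(r)^2\leq C(n^2+na(r)+\delta a(r)^2)$. We choose $\kappa$ and $\varepsilon$ so that $C\delta\leq1/2$. Then (\ref{small}) implies $a(r)\leq C_0n$.

Set $r_0=\max(1/\kappa,2^{d/2}C_0n/\varepsilon)$. Condition (\ref{small}) holds for $r=2^jr_0$ if $j$ is large. If it holds for $2r$, with $r\geq r_0$, then $a(r)\leq2^{d/2}C_0n\leq\varepsilon r$, so it holds for $r$. By induction it holds for $r_0$, and $\|\nabla u\|_\infty\leq\kappa r_0\leq Cn$.
\end{proof}

\medskip
We now compare two measures that differ only near two points.

\begin{proposition}\label{sens}
Let $\mu_i=\mu_0+\alpha_i$, $i=1,2$, have mass $T$. Assume that $\mu_0$ and $\alpha_i$ are nonnegative, that $\alpha_i$ has mass at most one and is supported within distance $K$ of $z_i\in\T$, and that $1+\|\nabla\varphi_{\mu_i}\|_\infty\leq K$. Then, for all $x\in\T$,
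\[
\big|(v_{\mu_1}-v_{\mu_2})(x)-(\varphi_{\mu_1}-\varphi_{\mu_2})(x)\big|\leq C(K\log L)^{d+1}\sum_{i=1}^2k_1(x-z_i).
\]
\end{proposition}

Part (a) of the proof uses the duality gap, as in stability estimates for transport maps such as \cite{Be}. Part (c) adapts the measure estimate of Caffarelli and Guti\'errez \cite{CG}, in the sliding paraboloid form of Savin \cite{Sa}. The Brunn-Minkowski inequality was used for discrete Monge-Amp\`ere equations by Nochetto and Zhang \cite{NZ}.

\medskip
\begin{proof}
By approximation we may assume that the measures have finite support in $\T$. By Proposition \ref{sup}, after multiplying $K$ by a constant, we may assume that $\|\nabla u_i\|_\infty\leq K$. Set
\[
\chi=u_1-u_2,\quad\Phi=\varphi_{\mu_1}-\varphi_{\mu_2},\quad U=\chi-\Phi,\quad V=v_1-v_2-\Phi,\quad\tau_i=\nabla\psi_i.
\]
Let $r=\beta K\log L$ and $s=\kappa r$. The small constant $\kappa$ and the large constant $\beta\geq1/\kappa$ will be chosen at the end, and the constants in (a)--(c) do not depend on them. Since $|V|\leq CL^2$, the result is trivial if $r>L$, and we assume $r\leq L$.

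Put $\rho(x)=Dr+\min_i|x-z_i|$, where $D=D(d)$ is so large that $\rho^{d-1}$ changes by a factor at most $1.01$ over a distance $30r$. Call $x$ \emph{far} if $\min_i|x-z_i|\geq30r$, and \emph{near} otherwise. At near points $\rho\leq Cr$. If $x$ is far, then on $B(x,20r)$ we have
\[
\mu_1=\mu_2,\qquad|\nabla\Phi|\leq C\rho(x)^{1-d},\qquad|\nabla^2\Phi|\leq C\rho(x)^{-d}.
\]
Moreover $|\nabla\Phi|\leq C$ everywhere. Define
\[
M=\max_x\rho(x)^{d-1}|V(x)|,\qquad M'=\max_x\rho(x)^{d-1}r^{-d}\int_{B(x,r)}|\nabla\chi|.
\]
It suffices to prove that $M\leq Cr^{d+1}$.

\smallskip
(a) We show that
\begin{equation}\label{a}
rM'\leq C(M+r^{d+1}).
\end{equation}
Let $x$ attain the maximum defining $M'$. If $x$ is near, use $|\nabla\chi|\leq2K$. Suppose that $x$ is far. Let $f$ be $\psi_1^*-\psi_2^*=v_2-v_1$ minus its value at $x$. Then $|f|\leq C(M+r)\rho(x)^{1-d}$ on $B(x,20r)$. The function
\[
g(y)=\psi_1(y)+\psi_1^*(\tau_2y)-y\cdot\tau_2y
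\]
is nonnegative. Adding the analogous function with the indices exchanged gives $g(y)\leq f(\tau_2y)-f(\tau_1y)$.

Take $\zeta$ as in the previous proof. Since $\mu_1=\mu_2$ on its support, $\int(\zeta f)(\tau_1y)dy=\int(\zeta f)(\tau_2y)dy$. Hence
\[
\bar g:=r^{-d}\int_{B(x,r)}g\leq r^{-d}\int f(\tau_1y)[\zeta(\tau_1y)-\zeta(\tau_2y)]dy\leq C\frac{M+r}rM'\rho(x)^{2-2d}.
\]

For a coordinate vector $\mathbf{e}$ and $0<h\leq r$, convexity gives
\[
\psi_1(y\pm h\mathbf{e})\geq\psi_1(y)\pm h\mathbf{e}\cdot\tau_2y-g(y),\qquad
\psi_1(y\mp h\mathbf{e})\geq\psi_1(y)\mp h\mathbf{e}\cdot\tau_1y.
\]
Consequently
\[
h|\mathbf{e}\cdot\nabla\chi(y)|\leq g(y)+[\psi_1(y+h\mathbf{e})+\psi_1(y-h\mathbf{e})-2\psi_1(y)].
\]
The bracket is nonnegative. By a discrete integration by parts, its integral against $\zeta$ is at most $Ch^2r^d(1+K/r)$. Thus $M'\rho(x)^{1-d}\leq C(\bar g/h+h)$. Optimizing in $h$, or using $|\nabla\chi|\leq2K$ if $\bar g>r^2$, we get $M'\rho(x)^{1-d}\leq C\sqrt{\bar g}$. Together with the bound on $\bar g$, this proves (\ref{a}).

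\smallskip
(b) Apply (\ref{taylor}) with $f=\Gamma*\theta_s(x-\cdot)$. Since $s\geq K$, for every $x$ we obtain
\begin{align*}
|\chi*\theta*\theta_s(x)-\Phi*\theta_s(x)|&\leq CK\int_\T\frac{|\nabla\chi(y)|\,dy}{(s+|x-y|)^d}
\leq CK\kappa^{-d}M'\int_\T\frac{\rho(y)^{1-d}dy}{(r+|x-y|)^d}\\
&\leq CK\kappa^{-d}M'\rho(x)^{1-d}\log L.
\end{align*}
The last inequality follows by treating separately the regions $\rho(y)\geq\rho(x)/2$ and $\rho(y)<\rho(x)/2$. On $B(x,20r)$, the mean of $|\chi-\chi*\theta*\theta_s|$ is at most $CsM'\rho(x)^{1-d}$, and $|\Phi-\Phi*\theta_s|\leq Cr^d\rho(x)^{1-d}$. Therefore
\begin{equation}\label{b}
r^{-d}\int_{B(x,20r)}|U|\leq C\rho(x)^{1-d}\big[(\kappa+\kappa^{-d}/\beta)\,rM'+r^d\big].
\end{equation}

\smallskip
(c) Translate so that the maximum defining $M$ is attained at $0$, and let $S=|V(0)|$. We show that
\begin{equation}\label{c}
S\leq Cr^{-d}\int_{B(0,20r)}|U|+Cr^{d+1}\rho(0)^{1-d}.
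\end{equation}
If $0$ is near, this holds because $|U-V|\leq K^2$ and $U$ is $CK$-Lipschitz. Suppose that $0$ is far. Exchanging the indices if necessary, we assume $V(0)=-S$.

Let $\ell$ be the affine function tangent to $\Phi$ at $0$. The number $K|\nabla\ell|$ and the supremum of $|\Phi-\ell|$ on $B(0,20r)$ are at most $Cr\rho(0)^{1-d}$. We may assume that both are less than $S/100$, since otherwise (\ref{c}) is clear. Then $f=v_2-v_1+\ell$ satisfies $f(0)=S$ and, by the maximality at $0$, $f\leq1.02\,S$ on $B(0,20r)$.

Set $\varepsilon=S/(100r^2)$ and, for $y\in B(0,r)$,
\[
q_y(x)=\tfrac12|x-y|^2-v_2(x)+v_2(0).
\]
Since $v_2$ is $r$-Lipschitz, we have $q_y(0)\leq r^2/2$, $q_y\geq-3r^2/2$ everywhere, and $q_y(x)\geq30r^2$ for $|x|\geq10r$. Hence every maximizer $x$ of $f-\varepsilon q_y$ on $B(0,20r)$ lies in $B(0,10r)$ and satisfies $f(x)\geq0.98\,S$. Notice that
\[
(f-\varepsilon q_y)(x)=\psi_1^*(x)-(1+\varepsilon)\psi_2^*(x)+(\nabla\ell+\varepsilon y)\cdot x+\text{constant}.
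\]

Some maximizer is an atom of $\mu_2$. Indeed, a maximizer $x$ belongs to a set $\partial\psi_2(y')$, which is the convex hull of atoms within distance $2K$ of $x$. On this set $\psi_2^*$ is affine, so $f-\varepsilon q_y$ is convex and attains its maximum at one of the atoms.

For an atom $x$, let $A_x$ be the compact set of those $y\in B(0,r)$ for which $x$ is a maximizer. Call $x$ a contact atom if $A_x$ is not empty. For such an atom, the maximality and the definition of the subdifferential give
\[
\partial\psi_1^*(x)+\nabla\ell+\varepsilon A_x\subset(1+\varepsilon)\,\partial\psi_2^*(x).
\]
Both subdifferentials have volume $\mu_1(\{x\})=\mu_2(\{x\})$. The Brunn-Minkowski inequality then yields $|A_x|\leq\mu_1(\{x\})$. As the sets $A_x$ cover $B(0,r)$, the contact atoms have total mass at least $|B(0,r)|$.

So the set of points $y$ such that $x=\tau_1y$ is a contact atom has volume at least $|B(0,r)|$, and it lies in $B(0,11r)$. At such a point, (\ref{v}) gives $u_2(y)-u_1(y)\geq v_2(x)-v_1(x)$. Therefore
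\[
-U(y)\geq f(x)-\ell(x)+\Phi(y)\geq S/2,
\]
and (\ref{c}) follows.

\smallskip
Combining (\ref{a}), (\ref{b}) and (\ref{c}) we obtain
\[
M\leq C(\kappa+\kappa^{-d}/\beta)(M+r^{d+1})+Cr^{d+1}.
\]
It remains to choose first $\kappa$ and then $\beta$ so that $C(\kappa+\kappa^{-d}/\beta)\leq1/2$.
\end{proof}

\medskip
We say that a functional $F$ \emph{has kernel} $k$ if, under the assumptions of Proposition \ref{sens}, its first variation satisfies
\begin{equation}\label{kernel}
|w_{\mu_1}(x)-w_{\mu_2}(x)|\leq C(K\log L)^{d+1}\sum_{i=1}^2k(x-z_i).
\end{equation}
By Newton's theorem, $\Gamma-G*\theta_R$ is the sum of a constant and a function bounded by $Ck_2I_{\{|x|\leq R\}}$. The constant plays no role, because $\alpha_1$ and $\alpha_2$ have the same mass. Thus Proposition \ref{sens} implies that
\begin{equation}\label{kernels}
\cE\text{ has kernel }k_2,\qquad F_R\text{ has kernel }R^\gamma k_{2-\gamma}\text{ for every }\gamma\in[0,1].
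\end{equation}

\section{Proof of Theorem \ref{thm1}}

We divide the proof into six steps. Following \cite{EKY}, we write $\xi\prec\xi'$ if, for all $\varepsilon,n>0$ and all large $L$, $P(\xi>L^\varepsilon\xi')\leq L^{-n}$. This is understood uniformly in times, starting points and couplings. When $0\leq\xi\leq L^C$ and $\xi'\geq L^{-C}$, the relation is preserved by conditional expectations, and by sums and integrals over $[0,T]$. If in addition $\xi'$ is deterministic, it is equivalent to $\|\xi\|_p\leq L^\varepsilon\xi'$ for all $p$, $\varepsilon$ and large $L$.

\medskip
\textit{Step 1 }We collect some estimates on Brownian paths. For a path $\omega$ in $\T$, of duration at most $T$, set
\[
N(\omega)=1+\sup_{I,x}\Big|\int_I\nabla\Gamma(x-\omega_s)ds\Big|,\qquad
O(\omega)=1+\sup_{|s-s'|\leq1}|\omega_s-\omega_{s'}|,
\]
where $I$ ranges over intervals. Both quantities are at most $CT$.

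\begin{lemma}\label{paths}
Let $W$ be a Brownian motion on $\T$, run on $[0,T]$. Then $N(W)+O(W)\prec1$. If $f(x)=(1+|x|)^{-a}$ with $a\geq0$, then
\begin{equation}\label{occ}
\sup_x\Big(\sum_{0\leq j\leq T}f(W_j-x)+\int_0^Tf(W_s-x)ds\Big)\prec\int_\T f.
\end{equation}
\end{lemma}

\begin{proof}
The bound on $O(W)$ follows from Gaussian tails. Since $p_j\leq C(j^{-d/2}+L^{-d})$ for $j\geq1$, the sum in (\ref{occ}) has expectation at most $C\int f$, for every $x$ and every starting point. By the Markov property its $p$th moment is at most $p!\,(C\int f)^p$. A union bound over a unit net of points $x$, together with $O(W)\prec1$, gives (\ref{occ}).

Next, $\partial_i\Gamma=-\frac12\Delta h$ with $h=2\partial_i(G*\Gamma)$. By (\ref{green2}), $h$ is bounded and $|\nabla h|\leq Ck_2$. By It\^o's formula, $\int_0^s\partial_i\Gamma(W_{s'}-x)ds'$ differs by a bounded term from a martingale. The quadratic variation of this martingale is $\prec\int k_2^2\leq C\log L$. We conclude by Burkholder's inequality and a union bound over a net of mesh $1/T$.
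\end{proof}

\begin{lemma}\label{coupling}
Let $x,x'\in\T$ and $h=|x-x'|$. There is a Markovian coupling of Brownian motions $Y,Y'$, started at $x,x'$, which agree after a time $\sigma$ such that $P(\sigma>s)\leq Ch/\sqrt s$ and
\[
\E\int_0^\sigma f(Y_s)ds\leq Ch\int_\T|y-x|^{1-d}f(y)dy\qquad(f\geq0).
\]
The same bound holds for $Y'$, with $x'$ in place of $x$.
\end{lemma}

\begin{proof}
Let the $i$th coordinates have opposite increments until they meet on the circle, at time $\sigma_i$, and equal increments afterwards. Then $\sigma=\max_i\sigma_i$, and $P(\sigma_i>s)\leq Ch/\sqrt s$ by the reflection principle. Let $\bar x$ be $x$ with its $i$th coordinate replaced by that of $x'$. The process $Y$ killed at $\sigma_i$ has occupation density $2[G(y-x)-G(y-\bar x)]$ on the slab $\{|y-x|\leq|y-\bar x|\}$. By (\ref{green}) this density is at most $Ch|y-x|^{1-d}$.
\end{proof}

\medskip
\textit{Step 2 }We estimate the dependence of the integrand on the past. For two paths $\omega,\omega'$, let $\cJ=\cJ(\omega,\omega')$ be the set of integers $j$ such that they differ somewhere on $[j,j+1]$. In the sequel $F$ is $\cE$ or $F_R$, and $Ak_b$ is one of the kernels in (\ref{kernels}).

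\begin{proposition}\label{past}
Let $W,W'$ be Brownian motions on $[0,r]$, started at $0$ and coupled in any way. Then
\[
|\bH_r(W)-\bH_r(W')|\prec A\sum_{j\in\cJ}\big(k_{b+1}(W_j)+k_{b+1}(W'_j)\big).
\]
\end{proposition}

\begin{proof}
Fix two paths $\omega,\omega'$ for which (\ref{H}) holds, and couple $Y,Y'$ as in Lemma \ref{coupling}, with $h\leq1$. Set
\[
\Theta(\omega)=F(\mu^\omega+\mu^{Y'})-F(\mu^\omega+\mu^Y).
\]
By (\ref{var}), $\Theta(\omega)$ is the mean over $a\in[0,1]$ of
\[
\int_0^{\sigma\wedge(T-r)}[w(Y'_s)-w(Y_s)]ds,
\]
where $w$ is the first variation at $\mu^\omega+a\mu^{Y'}+(1-a)\mu^Y$.

Replace $\omega$ by $\omega'$ on the intervals $[j,j+1]$, one at a time and in increasing order. Each intermediate path is an initial piece of $\omega'$ followed by a final piece of $\omega$. Hence (\ref{kernel}) applies to each replacement, with $z_1=\omega_j$, $z_2=\omega'_j$ and
\[
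K=K_0+N(Y)+N(Y'),\qquad K_0=N(\omega)+N(\omega')+O(\omega)+O(\omega').
\]
We obtain
\[
|\Theta(\omega)-\Theta(\omega')|\leq C(K\log L)^{d+1}\int_0^{\sigma\wedge(T-r)}[\Sigma(Y_s)+\Sigma(Y'_s)]ds,
\]
where $\Sigma(x)=A\sum_{j\in\cJ}(k_b(x-\omega_j)+k_b(x-\omega'_j))$.

Let $\Omega_0=\{N(Y)+N(Y')>L^\varepsilon\}$. By Lemma \ref{coupling} and (\ref{conv}), the expectation of the right-hand side on the complement of $\Omega_0$ is at most
\begin{equation}\label{good}
Ch(K_0+L^\varepsilon)^{d+1}(\log L)^{d+2}A\sum_{j\in\cJ}\big(k_{b+1}(\omega_j)+k_{b+1}(\omega'_j)\big).
\end{equation}
The first unit of time contributes at most $C$ to $N(Y)+N(Y')$. The Markov property at time $1$ and Lemma \ref{paths} therefore give
\[
P(\sigma>s,\Omega_0)\leq P(\sigma>s\wedge1)L^{-n},\qquad\text{so that}\qquad\E[(\sigma\wedge T)I_{\Omega_0}]\leq ChTL^{-n},
\]
for every $n$, uniformly in $h$. Since $K\leq CT$ and $k_{b+1}\geq cL^{-d}$, the contribution of $\Omega_0$ is also bounded by (\ref{good}). Divide by $h$, let $h$ tend to zero, and use $K_0\prec1$.
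\end{proof}

\medskip
\textit{Step 3 }We now expand the integrand as a martingale in the backward filtration. The next lemma will also be applied to the quadratic variation.

\begin{lemma}\label{mart}
Let $\Psi$ be a functional of paths on $[0,r]$, $r\leq T$, with $|\Psi|\leq L^C$. Let $f=A'k_a$, with $a\geq1$ and $1\leq A'\leq L^C$. Assume that, for any two Brownian motions started at $0$,
\[
|\Psi(W)-\Psi(W')|\prec\sum_{j\in\cJ}\big(f(W_j)+f(W'_j)\big).
\]
Let $\mathcal{G}_s$ be the filtration of $W$, and set $\Delta_j=\E[\Psi(W)|\mathcal{G}_{j+1}]-\E[\Psi(W)|\mathcal{G}_j]$. Then
\[
|\Delta_j|\prec A'k_{a+1}(W_j),\qquad|\Psi(W)-\E\Psi(W)|\prec A'\|k_{a+1}\|_{L^2(\T)}.
\]
\end{lemma}

\begin{proof}
Let $W'$ agree with $W$ up to time $j$ and have independent increments on $[j,j+1]$. From time $j+1$ on, couple the two paths as in Lemma \ref{coupling}, and let $\sigma\geq j+1$ be their meeting time. Then $\Delta_j=\E[\Psi(W)-\Psi(W')|\mathcal{G}_{j+1}]$. Since $O(W)+O(W')\prec1$, the assumption gives
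\[
|\Psi(W)-\Psi(W')|\prec f(W_j)+\int_{j+1}^{\sigma\wedge(T+1)}[f(W_s)+f(W'_s)]ds,
\]
where the paths are continued beyond time $r$. Condition on both paths up to time $j+1$. By Lemma \ref{coupling} and (\ref{conv}), the integral has conditional expectation at most
\[
CA'|W_{j+1}-W'_{j+1}|\,[k_{a+1}(W_{j+1})+k_{a+1}(W'_{j+1})]\log L\prec A'k_{a+1}(W_j).
\]
This proves the first bound. By (\ref{occ}), $\sum_j|\Delta_j|^2\prec A'^2\|k_{a+1}\|_{L^2}^2$, and the second bound follows from Burkholder's inequality.
\end{proof}

\medskip
Proposition \ref{past} allows us to take $\Psi=\bH_r$. Denote its martingale differences by $\Delta^F_j$. As $\E H_r=0$, we obtain
\begin{equation}\label{size}
|\Delta_j^F|\prec Ak_{b+2}(W^r_j),\qquad|H_r|\prec A\|k_{b+2}\|_{L^2},\qquad\Var F\prec TA^2\|k_{b+2}\|_{L^2}^2.
\end{equation}

\textit{Step 4 }We study $Q_R$ for $d\leq8$ and prove part (i). Take $R=L^{1-\delta}$, with $0<\delta\leq1/10$. Let $e_j$ be the real trigonometric orthonormal eigenfunctions of the unit torus, with $-\Delta e_j=\lambda_je_j$. Then
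\[
L^{-4}Q_R(\mu^B)=\sum_j\vartheta_j\lambda_j^{-1}Z_j^2,\qquad Z_j=t^{-1/2}\int_0^te_j(X_s)ds,
\]
where $\vartheta_j$ is the Fourier transform of $\theta$ at a frequency of length $L^{-\delta}\sqrt{\lambda_j}$. In particular $\vartheta_j\to1$ for each $j$, and $\sum_j|\vartheta_j|\lambda_j^{-2}\leq CL^{4\delta}$. By It\^o's formula,
\[
Z_j=2\lambda_j^{-1/2}\big(M^j_1+O(t^{-1/2})\big),\qquad M^j_a=(\lambda_jt)^{-1/2}\int_0^{at}\nabla e_j(X_s)\cdot dX_s.
\]
The functions $(\lambda_i\lambda_j)^{-1/2}\nabla e_i\cdot\nabla e_j$ are bounded by $2$ and have mean $\delta_{ij}$. Since $X$ mixes exponentially fast,
\[
\langle M^i,M^j\rangle_a=a\delta_{ij}+\epsilon^{ij}_a,\qquad\|\epsilon^{ij}_a\|_2\leq Ct^{-1/2},
\]
uniformly in $i$, $j$ and $a\leq1$. By the asymptotic version of Knight's theorem \cite[Chapter XIII, Theorem (2.3)]{RY}, any finite family of the variables $M^j_1$ converges in law to the corresponding family $\eta_j$.

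Moreover, $(M_1^j)^2=\langle M^j\rangle_1+2\int_0^1M^jdM^j$. An integration by parts shows that $\E\int_0^1M^iM^jd\epsilon^{ij}=O(t^{-1/2})$. Hence
\[
\operatorname{Cov}\big((M^i_1)^2,(M^j_1)^2\big)=4\E\int_0^1M^iM^jd\langle M^i,M^j\rangle+O(t^{-1/2})=2\delta_{ij}+O(t^{-1/2}).
\]
Since $t^{-1/2}\leq L^{-1}$, it follows that, uniformly over sets of indices $I$,
\begin{equation}\label{varQ}
\Var\Big(\sum_{j\in I}\vartheta_j\lambda_j^{-1}Z_j^2\Big)=32\sum_{j\in I}\vartheta_j^2\lambda_j^{-4}+O(L^{8\delta-1}).
\end{equation}

Suppose that $d\leq7$, so that $\sum_j\lambda_j^{-4}<\infty$. By (\ref{varQ}) the tail of the series has uniformly small variance. Therefore $L^{-4}(Q_R-\E Q_R)$ converges in law to $\sum_j4(\eta_j^2-1)\lambda_j^{-2}$, and its variance converges to $32\sum_j\lambda_j^{-4}$. On the other hand, (\ref{kernels}) with $\gamma=1/4$ and (\ref{size}) give
\[
\Var F_R\prec TR^{1/2}\|k_{15/4}\|_{L^2}^2\leq CR^{1/2}L^{15/2}=CL^{8-\delta/2}.
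\]
So $L^{-4}(F_R-\E F_R)$ tends to zero in $L^2(\Omega)$. In view of (\ref{scale}), this proves part (i).

For $d=8$, (\ref{varQ}) yields
\begin{equation}\label{Q8}
\Var Q_R\leq C\delta L^8\log L
\end{equation}
for large $L$, with $C$ independent of $\delta$.

\medskip
\textit{Step 5 }From now on $d\geq8$. Then $\|k_4\|_{L^2}^2\leq C\log L$. By (\ref{kernels}) and (\ref{size}), the integrands of $\cE$ and $F_R$ satisfy
\begin{equation}\label{bounded}
|H_r|\prec1,
\end{equation}
and $\Var\cE\prec L^d$. The next lemma gives the reverse bound, and with (\ref{scale}) it proves the statements on the variance in part (ii).

\begin{lemma}\label{lower}
If $d=8$, then $\Var\cE\geq cL^8\log L$. If $d\geq9$, then $\Var\cE\geq L^{d-\varepsilon}$ for every $\varepsilon>0$ and all large $L$.
\end{lemma}

\begin{proof}
Fix $r\in[T/2,3T/4]$ and write $W=W^r$. We use the decomposition $\cE=Q_1+F_1$. The backward martingale differences of the integrand of $\cE$ are $\Delta^{Q_1}_j+\Delta^{F_1}_j$. Since $F_1$ has kernel $k_1$, (\ref{size}) gives $|\Delta^{F_1}_j|\prec k_3(W_j)$. By (\ref{HQ}) and It\^o's formula,
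\[
\Delta^{Q_1}_j=-2\int_j^{j+1}\nabla^2\Gamma_{r,s}(W_s)\,dW_s,\qquad\Gamma_{r,s}=\int_0^{r-s}P_{s'}\Gamma_r\,ds'.
\]
For $s\leq T/4$, the trace of $\nabla^2\Gamma_{r,s}$ is
\[
2(P_{r-s}\Gamma_r-\Gamma_r)=-4G*\Gamma+O(L^Ce^{-cT/L^2}).
\]
Let $0<\varepsilon\leq1/4$ and $\Omega_j=\{L^\varepsilon\leq|W_j|\leq L^{1/2}\}$. By (\ref{green3}), for $j+1\leq T/4$ we have
\[
\E\big[|\Delta^{Q_1}_j|^2\,\big|\,\mathcal{G}_j\big]\geq c|W_j|^{8-2d}\quad\text{on }\Omega_j.
\]
On the same event $k_3(W_j)^2\leq L^{-2\varepsilon}|W_j|^{8-2d}$. If $j\geq L^2$, the density of $W_j$ is at least $cL^{-d}$. By orthogonality of martingale differences,
\begin{align*}
\E|H_r|^2&\geq\sum_{L^2\leq j\leq T/4-1}\E\Big[\Big(\tfrac12|\Delta^{Q_1}_j|^2-|\Delta^{F_1}_j|^2\Big)I_{\Omega_j}\Big]\\
&\geq c\int_{L^\varepsilon\leq|x|\leq L^{1/2}}|x|^{8-2d}dx.
\end{align*}
The last integral is at least $c\log L$ if $d=8$, and at least $cL^{-\varepsilon(d-8)}$ if $d\geq9$. Integrate in $r$ and recall that $\varepsilon$ is arbitrary.
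\end{proof}

\medskip
\textit{Step 6 }We finally show that the quadratic variation in (\ref{co}) concentrates around its mean, which is $\Var F$.

\begin{lemma}\label{bracket}
If $d\geq8$, then
\[
\Big|\int_0^T|H_r|^2dr-\Var F\Big|\prec AL^{b+2+d/2}.
\]
\end{lemma}

\begin{proof}
Set $\Psi(B)=\int_0^T|H_r|^2dr$. Let $B,B'$ be two Brownian motions started at $0$, with integrands $H,H'$, and let $\cJ=\cJ(B,B')$. If $\cJ$ is empty, then $\Psi(B)=\Psi(B')$. The set of times $r$ with $B_r\neq B'_r$ has measure at most $\#\cJ$, and for these times we use (\ref{bounded}).

If $B_r=B'_r$, the paths seen backward from $r$ differ only at the times at which $B$ and $B'$ differ. Then Proposition \ref{past}, the bound (\ref{bounded}) and $O(B)+O(B')\prec1$ give
\[
\big||H_r|^2-|H'_r|^2\big|\prec A\sum_{j\in\cJ}\big(k_{b+1}(B_j-B_r)+k_{b+1}(B'_j-B'_r)\big).
\]
Integrating in $r$, and using (\ref{occ}) and $\int k_{b+1}\leq CL^{b+1}$, we obtain
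\[
|\Psi(B)-\Psi(B')|\prec AL^{b+1}\,\#\cJ.
\]
Thus Lemma \ref{mart} applies with $a=d$ and $A'=AL^{b+1}$. Since $\|k_{d+1}\|_{L^2}=L^{1+d/2}$, the result follows.
\end{proof}

\medskip
By the Dambis-Dubins-Schwarz theorem, $(F-\E F)/\sqrt{\Var F}$ is the value of a Brownian motion at the time $\int_0^T|H_r|^2dr/\Var F$. It therefore converges in law to $N(0,1)$ whenever this time tends to $1$ in probability.

For $d\geq9$ take $F=\cE$, with kernel $k_2$. The bound in Lemma \ref{bracket} is $L^{4+d/2}\leq L^{d-1/2}$. By Lemma \ref{lower} it is negligible compared with $\Var\cE$, and the central limit theorem follows.

For $d=8$ take $F=F_R$ with $R=L^{1-\delta}$, and use the kernel $Rk_1$. By (\ref{Q8}) and Lemma \ref{lower},
\begin{equation}\label{ratio}
\Var Q_R\leq C\delta\Var\cE
\end{equation}
for large $L$. If $\delta$ is small, this implies $\Var F_R\geq cL^8\log L$, whereas the bound in Lemma \ref{bracket} is $L^{8-\delta}$. Hence $(F_R-\E F_R)/\sqrt{\Var F_R}$ converges in law to $N(0,1)$. By (\ref{ratio}), this variable is at distance at most $C\sqrt\delta$ in $L^2(\Omega)$ from $(\cE-\E\cE)/\sqrt{\Var\cE}$. Letting $\delta$ tend to zero completes the proof of Theorem \ref{thm1}.

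\end{document}
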